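\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\circinf}{\sss^1_{\infty}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Int}{\mathrm{Int}}

\newcounter{Item}[section]
\renewcommand{\theItem}{\thesection.\arabic{Item}}
\newenvironment{Stmt}[1]{\refstepcounter{Item}\par\vspace{0.3cm}\noindent
{\bf (\theItem)}\ {\sc #1:}\ \it}{\par\vspace{0.3cm}}
\newenvironment{Pf}{\par\noindent{\sc Proof:} }{\quad$\blacksquare$\par\vspace{0.3cm}}
\title{Geometric monodromy over surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A surface bundle is flat if its monodromy can be realised by a group of diffeomorphisms of the fibre, and it is a well-known question whether this is always possible when the base is a surface. We prove that for each $g\geq 2$ there is an $h_0(g)$ such that every bundle with fibre genus $g$ over a closed surface of genus at least $h_0(g)$ carries a smooth flat connection. Nothing is assumed about the monodromy, and the base is neither stabilised nor covered. In particular, for fixed fibre genus all but finitely many Kodaira fibrations, and all but finitely many atoroidal bundles, are flat.
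\end{abstract}

\section{Introduction}

A surface bundle over a surface is a smooth oriented fibre bundle $X\rightarrow B$ whose base is a closed surface of some genus $h$ and whose fibre $\Sigma_g$ is a closed surface of genus $g$. We always take $g\geq 2$. The bundle is then determined by its monodromy
$$\rho:\pi_1(B)\rightarrow\Gamma_g,$$
a homomorphism to the mapping class group \cite{EE}. It is \emph{flat} if $X$ has a smooth foliation complementary to the fibres, or equivalently if $\rho$ lifts to a homomorphism $\pi_1(B)\rightarrow\Diff(\Sigma_g)$.

One can always choose diffeomorphisms to represent a set of generators. Smith \cite{Smith} studied Lefschetz fibrations by making such choices and lifting them to the hyperbolic disc. The chosen maps satisfy the defining relation only up to an isotopy. This isotopy is invisible on the circle at infinity, but it has to be followed as soon as one asks about points of the fibre, as in the study of sections (for which see \cite{BH,LS}). Flatness means that the isotopy can be dispensed with altogether.

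Morita \cite{Morita} used characteristic classes to find non-flat surface bundles over six-manifolds. Over a surface there is no such obstruction: Kotschick and Morita \cite{KM} showed that every bundle becomes flat after \emph{stabilisation}, that is, after enough handles with trivial monodromy are added to the base. This leaves the following problem, posed in \cite{BCS} and surveyed in \cite{MT}.

\begin{Stmt}{Question}\label{question}\rm
Is every surface bundle over a surface flat?
\end{Stmt}

Much of the evidence has pointed to a negative answer. Circle bundles are subject to the Milnor--Wood inequality. Bestvina, Church and Souto \cite{BCS} proved that the answer is no if the fibre carries a marked point, even over bases of arbitrarily large genus, and that certain Atiyah--Kodaira bundles have no flat connection invariant under their deck group. Moreover stabilisation works by writing a diffeomorphism isotopic to the identity as a product of commutators, and Bowden, Hensel and Webb \cite{BHW} showed that no bounded number of commutators suffices. Nonetheless, for each fibre genus the answer is yes over all but finitely many bases.

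\begin{Stmt}{Theorem}\label{main}
For every $g\geq 2$ there is an integer $h_0(g)$ such that every $\Sigma_g$-bundle over a closed surface of genus at least $h_0(g)$ is flat.
\end{Stmt}

The connections are of class $C^\infty$. One immediate consequence is a uniform version of the theorem of Kotschick and Morita.

\begin{Stmt}{Corollary}
Every $\Sigma_g$-bundle over a surface is flat after $h_0(g)$ stabilisations. If the base has genus at least two, the pull-back to any connected covering of degree at least $h_0(g)$ is flat.
\end{Stmt}

Two classes of bundles satisfy finiteness theorems of Arakelov--Parshin type. For fixed $g$ and $h$ there are only finitely many atoroidal bundles \cite{Bowditch}; examples were found by Kent and Leininger \cite{KL}. There are also only finitely many Kodaira fibrations up to smooth isomorphism, since their total spaces fall into finitely many deformation classes \cite{Gieseker} and each fibres in finitely many ways \cite{Johnson}. Hence:

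\begin{Stmt}{Corollary}
For each $g$, all but finitely many smooth types of Kodaira fibration, and all but finitely many atoroidal bundles, with fibre $\Sigma_g$ are flat.
\end{Stmt}

To prove (\ref{main}) we cut $B$ into polygons with a single vertex. Away from the vertex flat connections are plentiful, and the problem is to kill the holonomy $f$ around it. We glue by diffeomorphisms which match up certain pairs of curves. After the polygons have been twisted many times along a simple loop with pseudo-Anosov monodromy, an argument in the hyperbolic disc shows that $f$ moves points very little, \emph{whichever} such diffeomorphisms are used. The remaining freedom is enough to create leaves with handles, and along these the fragments of $f$ can be traded for commutators. This occupies the fourth and fifth sections. The genus of the base enters in the third, where we show that $B$ must contain a subsurface suitable for the construction. The last section deals with reducible monodromy. Our $h_0(g)$ is very large, and (\ref{question}) remains open for smaller bases.

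\section{Polygons and the hyperbolic disc}

Everything is smooth and oriented. A \emph{block} in $B$ is a compact subsurface of positive genus with one boundary circle. Disjoint blocks may be \emph{joined} along arcs to form larger ones.

Since we shall have to cut the fibre up, let $S$ denote a connected hyperbolic surface of finite area, with universal cover the disc $D$, circle at infinity $\circinf$ and mapping class group $\Gamma(S)$. Fix cylindrical co-ordinates on the ends of $S$, if there are any. A diffeomorphism is \emph{standard} if, outside a compact set, it permutes the ends by the identity in these co-ordinates. Curves are simple, closed, essential and non-peripheral. Laminations are compact and geodesic, and carry the Hausdorff topology; convergence of measured laminations up to scale will be called \emph{projective}.

The following facts can be found in \cite{Ivanov}.
\begin{itemize}
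\item A pseudo-Anosov class $u$ has two invariant projective laminations $\lambda^{\pm}$, which are minimal, filling and uniquely ergodic and have virtually cyclic stabilisers. The powers $u^j$ converge projectively to $\lambda^+$, locally uniformly away from $\lambda^-$.
\item Call an element of $\Gamma_g$ \emph{pure} if it acts trivially on $H_1(\Sigma_g;\zz/3)$. A group of pure classes has a canonical reduction system of disjoint curves. It preserves each complementary \emph{piece} and each end of each piece. On a piece it induces the trivial group, a cyclic group generated by a pseudo-Anosov class, or a \emph{non-elementary} group, meaning one which contains two pseudo-Anosov classes with no common lamination. A non-elementary group has no finite orbit of curves or of projective laminations.
\end{itemize}

We need two results on diffeomorphism groups. The first removes singularities from a flat connection.

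\begin{Stmt}{Lemma}\label{absorb}
Let $U$ be a compact disc or annulus, $T$ a surface of genus two with one boundary circle and $Q\subset\Int(T)$ a finite set. Suppose a flat $U$-bundle over $T\backslash Q$ has all its holonomy equal to the identity near $\partial U$, and that the holonomy around each point of $Q$ is isotopic to the identity relative to $\partial U$. Then the connection can be changed, away from $\partial T$ and $\partial U$, to a flat connection with trivial holonomy around each point of $Q$.
\end{Stmt}

\begin{Pf}
Assume $Q\neq\emptyset$. The mapping class group of $U$ is abelian, so the holonomy along $\partial T$ is isotopic to the identity. By Burago, Ivanov and Polterovich \cite{BIP}, every element of the identity component of the compactly supported diffeomorphism group of $\Int(U)$ is a product of two commutators in that component. Assign the four resulting diffeomorphisms to the usual generators of $\pi_1(T)$. If $U$ is an annulus, restore the original mapping classes by multiplying them by powers of a Dehn twist supported still closer to $\partial U$; this does not affect the commutators. The new flat bundle agrees with the old one over $\partial T$ and has the same monodromy. Since $T\backslash Q$ retracts to a graph containing $\partial T$, the two smooth bundles are isomorphic relative to $\partial T$ and $\partial U$.
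\end{Pf}

For the second, let $H\subset S$ be a finite disjoint union of closed discs and closed cylindrical neighbourhoods of all the ends. Collapsing each component of $H$ to a point gives a closed surface. Pull back a metric on this surface to a pseudo-metric $d$ on $S$.

\begin{Stmt}{Lemma}\label{fragment}
Let $V_1,\ldots,V_5$ be an open cover of $S$, with $H$ contained in $V_1$ and disjoint from the closures of the other $V_j$. There is an $\epsilon>0$ such that any compactly supported diffeomorphism $f$, isotopic to the identity and satisfying $d(z,f(z))<\epsilon$ for all $z$, is a product in any prescribed order of diffeomorphisms $f_1,\ldots,f_5$, with $f_j$ compactly supported in $V_j$.
\end{Stmt}

\begin{Pf}
For a closed surface and a genuine metric this is the $C^0$ fragmentation lemma \cite[Proposition A.1]{Militon}. In general fill in the cusps. The collapsing map is a uniform limit of diffeomorphisms $\iota$ which agree with it outside a small fixed neighbourhood of $H$. The cover $\{\iota(V_j)\}$ is then independent of $\iota$, and we fragment $\iota f\iota^{-1}$. Every factor but $f_1$ is the identity near $H$, so $f_1$ is the identity near the cusps.
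\end{Pf}

Now let $\rho:\pi_1(B)\rightarrow\Gamma(S)$ be given, and let $B$ be cut into polygons by loops based at a point $v$. The lifts of $v$ to the universal cover $\tilde B$ are indexed by $\pi_1(B)$. Fix a curve $c\subset S$ and \emph{label} the vertex $\gamma$ by the isotopy class $\rho(\gamma)c$. Assume that adjacent vertices have distinct labels. Choose a lift of each polygon, and for each polygon separately choose curves representing the labels of its vertices, subject to the condition

\begin{quote}
$(*)$\quad curves one or two steps apart around a polygon are in minimal position or equal.
\end{quote}

Geodesics would do, but we shall need other choices. Each side carries a pair of curves, whose complementary regions we call the \emph{cells} of that side. A pair of non-isotopic curves in minimal position is unique up to ambient isotopy \cite[Lemma 2.9]{FM}. So if the deck transformation $\gamma$ identifies two sides, there is a standard diffeomorphism in the class $\rho(\gamma)$ taking one pair of curves to the other. Such a \emph{gluing map} matches the cells of the two sides, and may be altered by any compactly supported isotopy of the cells. Gluing the products of the polygons with $S$ gives a flat bundle over $B\backslash\{v\}$ with monodromy $\rho$. Let $f$ be its holonomy around $v$, read in a chosen corner at the vertex $1$, and let $M$ be the total number of corners. The whole construction rests on the next estimate.

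\begin{Stmt}{Proposition}\label{small}
Let $\lambda^+$ be the attracting lamination of a pseudo-Anosov class. Let $c$ be geodesic, and let $\Theta$ be the union of $c$ with finitely many arcs of non-boundary leaves of $\lambda^+$ having their end-points on $c$. There is a projective neighbourhood of $\lambda^+$, depending only on $\Theta$, with the following property. Suppose it contains the labels of all vertices of $\tilde B$ adjacent to $1$, and that the curves at the chosen corner and at its two neighbours are geodesic. Then, for any choice of gluing maps, each $z\in S$ is connected to $f(z)$ by a chain of at most $3M$ closures of components of $S\backslash\Theta$.
\end{Stmt}

\begin{Pf}
Travel once around $v$, identifying the fibres by parallel transport. The curve attached to $v$ is $c$ throughout. The curves at the far ends of the edges we cross form a sequence $\omega_0,\ldots,\omega_M$, where $\omega_0$ is geodesic and $\omega_M=f^{-1}(\omega_0)$. Each $\omega_i$ represents the label of a vertex adjacent to $1$. By $(*)$ it is in minimal position with $c$, and is in minimal position with or equal to $\omega_{i+1}$. Choose diffeomorphisms $\chi_i$, isotopic to the identity, which preserve $c$ and take $\omega_i$ to a geodesic. We may take $\chi_0=1$ and $\chi_M=f$. Lift them to $D$ so that they fix $\circinf$.

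It is enough to treat a point $z\in D$ lying on no lift of any of these curves. The points $z_i=\tilde\chi_i(z)$ all lie in one component $P$ of the complement of the lifts of $c$. This is a convex set, divided up by a locally finite family of disjoint compact chords coming from $\Theta$. We claim that at most two chords separate $z_i$ from $z_{i+1}$, which will prove the proposition.

Suppose three do, and let $\ell$ be the complete leaf containing the middle one. A non-boundary leaf is a limit, from either side, of leaves sharing no end-point with it. Each of these is in turn approximated by lifts of any geodesic projectively close to $\lambda^+$. Hence $\chi_i(\omega_i)$ has a lift whose closure is disjoint from that of $\ell$ and which crosses $P$ between the first and second chords. Similarly $\chi_{i+1}(\omega_{i+1})$ has such a lift between the second and third. There are finitely many chords up to deck transformations, so one neighbourhood of $\lambda^+$ guarantees this in all cases.

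These two lifts bound half-planes with disjoint closures in $D\cup\circinf$, containing $z_i$ and $z_{i+1}$ respectively. Their preimages under $\tilde\chi_i$ and $\tilde\chi_{i+1}$ both contain $z$. But those preimages meet $\circinf$ in disjoint intervals, and are bounded by lifts of $\omega_i$ and $\omega_{i+1}$. Such lifts form no bigon, so the preimages are disjoint. This is a contradiction.
\end{Pf}

\section{Simple loops in a large base}

Return to $\rho:\pi_1(B)\rightarrow\Gamma_g$. Write $G$ for its image and $G_0$ for the normal subgroup of pure classes in $G$. For a group $K$ of pure classes let $\Fix(K)$ be the set of minimal laminations in $\Sigma_g$, curves included, which are fixed by every element of $K$. It consists of the reduction system, all the minimal laminations in pieces where $K$ is trivial, and two laminations for each piece where $K$ is infinite cyclic. At each step of a strictly decreasing chain of such sets, either the subsurface filled by the fixed curves shrinks or the laminations of a cyclic piece are lost. Chains therefore have length bounded in terms of $g$. The \emph{depth} of $K$ is the length of the longest chain descending to $\Fix(K)$.

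A block determines a subgroup $K\subset G$ up to conjugacy. We call the block \emph{pure} if $K\subset G_0$, and \emph{full} if in addition $\Fix(K)=\Fix(G_0)$. A full block is non-elementary on every piece on which $G_0$ is.

\begin{Stmt}{Proposition}\label{full}
If the genus of $B$ is large enough in terms of $g$ and $k$, then $B$ contains $k$ disjoint full blocks.
\end{Stmt}

\begin{Pf}
We show by induction on $e$ that, for every $k$, a base of large enough genus contains $k$ disjoint pure blocks each of which is full or has depth at least $e$. This suffices, since depth is bounded. A homomorphism from a closed surface group to a finite group is trivial on some genus one block once the genus exceeds the order of the group \cite[Proposition 6.16]{DT}. Applying this repeatedly gives the case $e=0$.

For the inductive step begin with very many blocks, none of which we may suppose to be full. Connect them to a base-point by disjoint arcs. This orders them and assigns to each a definite set $\Fix(K)$. Joining two neighbours with different sets gives a block of depth at least $e+1$. If we cannot find $k$ disjoint pairs of this kind, there are $2k$ consecutive blocks with the same set $\Phi$. Let $Y$ be the block obtained by joining all of these.

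Suppose first that $\Phi$ is not $G$-invariant. Since $\pi_1(B)$ is generated by $\pi_1(Y)$ and simple loops outside $Y$, one such loop $\gamma$ moves $\Phi$. Join the first $k$ blocks to the last $k$, in nested pairs, along $k$ parallel arcs running once around $\gamma$. The new blocks have fixed sets of the form $\Phi\cap\rho(\gamma)^{\pm1}\Phi$, and so depth at least $e+1$.

Suppose instead that $\Phi$ is $G$-invariant. Then $\pi_1(B)$ acts on $\Phi$ and on $H_1(\Sigma_g;\zz/3)$, and $\pi_1(Y)$ acts trivially on both. As $\Phi\neq\Fix(G_0)$, some loop $\gamma$ outside $Y$ acts trivially on the homology but not on $\Phi$. In each of the first $k$ blocks choose a handle and slide one of its feet around $\gamma$, avoiding the other blocks. The images of the first $k$ blocks under this diffeomorphism of $B$ are pure and act non-trivially on $\Phi$. Joining each to one of the last $k$ again increases the depth.
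\end{Pf}

A non-elementary block need not contain any \emph{simple} loop with pseudo-Anosov monodromy; point-pushing gives an example. Several blocks together do better. The device of enlarging supports by multiplying high powers is familiar from work of Mangahas \cite{Mangahas}, and we have to carry it out with simple loops.

\begin{Stmt}{Proposition}\label{schottky}
Let $S$ be a piece on which $G_0$ is non-elementary, and let $Y$ be obtained by joining $k$ disjoint full blocks. If $k$ is large enough in terms of $g$ and $n$, then $Y$ contains a block $Z$ of genus $n$ such that $\pi_1(Z)\rightarrow\Gamma(S)$ is injective and takes some non-separating simple loop to a pseudo-Anosov class.
\end{Stmt}

\begin{Pf}
All monodromies are now taken in $\Gamma(S)$. An embedded arc which crosses $j$ of the blocks in turn may be re-routed inside each of them. The possible monodromies form a set $A_1\cdots A_j\gamma_0$, where each $A_i$ contains $1$ and generates a non-elementary group. Such a group preserves no non-empty finite set of projective laminations and no proper essential subsurface. Applying the $A_i$ one at a time, we deduce two things. A projective lamination has more than $j$ images under the possible monodromies. And once $j$ is large in terms of $g$ the images of a curve fill $S$, so that one of them crosses any prescribed curve. Note also that if a block contains a non-separating simple loop with monodromy $\tau$, we can make the arc cross this loop once and then twist along it, inserting any power of $\tau$.

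We first find pseudo-Anosov loops, using the subsurface distances $d_R$ of Masur and Minsky \cite{MM}. Say that $R\subset S$ is \emph{active} for $\tau$ if it is a pseudo-Anosov piece of $\tau$, or if $\tau$ is a multitwist and $R$ is one of its annuli. Then $\tau$ has positive translation length for $d_R$. Each of our blocks has a non-separating simple loop with non-trivial monodromy, and this has an active subsurface. Suppose two blocks contain such loops, with monodromies $\tau,\tau'$ and proper active subsurfaces $R,R'$. Using a bounded number of further blocks we form a non-separating simple loop with monodromy
$$\psi=\tau^j\,\gamma\,(\tau')^j\,\gamma',$$
where $\partial R$ crosses $\gamma\,\partial R'$, $\partial R'$ crosses $\gamma'\partial R$, and $j$ is arbitrary. Put $R_{2i}=\psi^iR$ and $R_{2i+1}=\psi^i\tau^j\gamma R'$. Consecutive boundaries cross, and all the numbers $d_{R_i}(\partial R_{i-1},\partial R_{i+1})$ are as large as we please when $j$ is large.

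Behrstock's inequality \cite{Behrstock}, with the constants given in \cite{Mangahas}, says that if $d_{R_i}(b,\partial R_{i\pm1})\geq10$ for a multicurve $b$, then $b$ crosses $\partial R_{i\pm1}$ and $d_{R_{i\pm1}}(b,\partial R_i)\leq4$. The hypothesis then holds again one step further along, and so propagates indefinitely. Taking $b=\partial R_0$ gives $d_{R_i}(\partial R_0,\partial R_{i+1})\leq 4$ for all $i<-1$, and the same argument shows that the $R_i$ are distinct. Suppose a curve $b$ fixed by $\psi$ cuts $R_0$ or $R_1$. Its projection is far from one of the two neighbouring boundaries. So, up to reversing the indices, $d_{R_i}(b,\partial R_{i-1})\leq4$ for all large $i$, and hence for all $i$ by invariance. Then $d_{R_i}(b,\partial R_0)$ is large for every $i<-1$, whereas two multicurves are far apart in only finitely many subsurfaces \cite{MM}.

Thus no fixed curve of $\psi$ cuts $R_0$ or $R_1$. As $\psi$ is induced by a pure class, it has a pseudo-Anosov piece containing both, and so strictly larger than either. Repeating this step a bounded number of times, we see that a bounded number of the given blocks can be joined into one containing a non-separating simple loop with pseudo-Anosov monodromy.

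Now take a rose of $2n$ loops in $Y$ whose neighbourhood $Z$ is a block of genus $n$, and lead each loop through its own supply of blocks. We can give the loops monodromies $\psi_i=\gamma_i\tau_i^j\gamma_i'$, with $\tau_i$ pseudo-Anosov and with the $4n$ laminations
$$\gamma_i\lambda^+(\tau_i),\qquad(\gamma_i')^{-1}\lambda^-(\tau_i)$$
all distinct. Choose small disjoint projective neighbourhoods $O_i^{\pm}$ of these. For large $j$ the class $\psi_i^{\pm1}$ maps the complement of $O_i^{\mp}$ into $O_i^{\pm}$, and at least doubles lengths on that complement. By ping-pong the $\psi_i$ generate freely. A finite orbit of curves under $\psi_1$ would avoid one of $O_1^{\pm}$, which the doubling forbids; so $\psi_1$ is pseudo-Anosov.
\end{Pf}

\section{Shrinking the holonomy}

When $S$ has ends, their Euler classes obstruct flat connections with standard holonomy. We therefore aim at the following.

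\begin{Stmt}{Definition}
A homomorphism $\rho:\pi_1(B)\rightarrow\Gamma(S)$ is \emph{almost flat} at a block $Y$ if there are a genus two block $T\subset Y$, a finite set $Q\subset\Int(T)$, a flat $S$-bundle over $B\backslash Q$ with monodromy $\rho$ and standard holonomy, and a finite disjoint union $U$ of closed discs and cylindrical ends in a fibre over $T$, such that
\begin{itemize}
\item the holonomy of each loop in $T\backslash Q$ preserves each component of $U$ and is the identity near $\partial U$;
\item the holonomy around each point of $Q$ is supported in $\Int(U)$.
\end{itemize}
\end{Stmt}

For closed $S$ this implies flatness, by (\ref{absorb}). This section and the next prove:

\begin{Stmt}{Proposition}\label{criterion}
There is an $n$, depending only on the topology of $S$, with the following property. Let $Z\subset B$ be a block of genus $n$. Suppose that $\rho$ is injective on $\pi_1(Z)$, that $\rho(\pi_1Z)$ preserves each end of $S$, and that some non-separating simple loop $u\subset Z$ has pseudo-Anosov monodromy. Then $\rho$ is almost flat at $Z$.
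\end{Stmt}

We drop $\rho$ from the notation, and write $\lambda^{\pm}$ for the laminations of $u$. Let $\mathcal{E}$ be the set of laminations containing $\lambda^-$. They are obtained by adding diagonals to its complementary regions, so $|\mathcal{E}|<r$ for some $r$ depending only on the topology of $S$. We take $n=5r+2$. Choose $m>0$ so that $u^m$ preserves every side of every complementary region of $\lambda^-$.

\begin{Stmt}{Lemma}\label{limits}
If a lamination $\Lambda$ does not contain $\lambda^+$, then $u^{-mj}\Lambda$ converges to some $\Lambda_\infty\in\mathcal{E}$, which is a locally constant function of $\Lambda$. If $\psi\in\Gamma(S)$ and $\psi\lambda^-\neq\lambda^+$, there is a $\hat\lambda\in\mathcal{E}$ which satisfies $(\psi\hat\lambda)_\infty=\hat\lambda$ and is a limit of images of $\lambda^-$ under mapping classes.
\end{Stmt}

\begin{Pf}
A measured sublamination of $\Lambda$ is attracted to $\lambda^-$, so every limit point of the sequence lies in $\mathcal{E}$. Lift a complementary region of $\lambda^-$ to a polygon in $D$, and lift $u^{-m}$ so as to fix its vertices. By Nielsen's theory \cite{CB,HT} each vertex attracts an open interval of $\circinf$, whose ends are end-points of leaves of $\lambda^+$. A diagonal of the polygon belongs to every limit point if $\Lambda$ has a leaf joining the two corresponding intervals, and to none otherwise. This proves convergence. The two intervals have disjoint closures, and no leaf of $\Lambda$ is asymptotic to a leaf of $\lambda^+$, so the condition is open and closed in $\Lambda$.

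For the last part put $\lambda_0=\lambda^-$ and $\lambda_{i+1}=(\psi\lambda_i)_\infty$. Since $\lambda_0\subset\lambda_1$ the sequence increases, and so stabilises at some $\hat\lambda$. Inductively each term is a limit of images of $\lambda^-$.
\end{Pf}

We next choose the polygons. Consider the words
$$p=xyx^{-1}y^{-1},\qquad u=w_1\cdots w_r\,a,$$
where each $w_i$ has the form $s_1\cdots s_{10}\,s_1^{-1}\cdots s_{10}^{-1}$ in its own ten letters. A polygon with sides $p\,tut^{-1}a^{-1}$ and one free side closes up to a surface of genus $n$ with one vertex and one boundary circle. In it the diagonal $u$ is a non-separating simple loop. We can therefore identify this surface with $Z$ so that the two meanings of $u$ agree. Cutting $B\backslash Z$ along further loops at the vertex presents $B$ as a polygon with boundary word
$$p\;t\,u\,t^{-1}a^{-1}\,W.$$

Since $u$ belongs to a basis of the free group $\pi_1(Z)$, and the stabilisers of $\lambda^\pm$ are virtually cyclic, both stabilisers meet $\pi_1(Z)$ in $\langle u\rangle$. In particular no element of $\pi_1(Z)$ takes $\lambda^-$ to $\lambda^+$, for it would normalise $\langle u\rangle$. Put $\beta=pt$, and call an element of $\pi_1(B)$ \emph{good} if it does not fix $\beta\lambda^-$. A non-trivial reduced word in $\pi_1(Z)$ is good unless it has the form $\beta u^j\beta^{-1}$. Thus $W$, which represents $\partial Z$, is good, and so is at least one of its letters. If a good letter of $W$ is adjacent to one which is not, we replace the latter edge by the diagonal spanning the two, which is good. So we may assume that every letter of $W$ is good.

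Apply (\ref{limits}) to the $r$ classes $\psi=w_1\cdots w_i\beta$. Two indices $i<i'$ give the same $\hat\lambda$, which we now fix. The initial subwords of $u$ from $w_1\cdots w_i$ to $w_1\cdots w_{i'}$ inclusive will be called \emph{inner}, and these two \emph{extreme}. From now on $s_1,\ldots,s_{10}$ are the letters of $w_{i+1}$.

Let $k$ and $L$ be positive multiples of $m$. By Dehn twisting along $u$ we may replace $t$ in the boundary word by $t_L=tu^{-L-k}$. The vertices $pt_L\gamma$, for $\gamma$ inner, span the \emph{inner polygon}. Cut this off by the diagonal between its extreme vertices. Draw two more diagonals, from $p$ to the first extreme vertex and from the second to $ptut^{-1}$. These cut off two \emph{lateral} polygons, and what remains is the \emph{outer} polygon, with vertices
$$1,\ \ x,\ \ xy,\ \ xyx^{-1},\ \ p,\ \ \mbox{the two extreme vertices},\ \ ptut^{-1},\ \ ptut^{-1}a^{-1},\ \ldots$$
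The number $M$ of corners is independent of $k$ and $L$.

After conjugating $\rho$ we may label the vertex $\gamma\in\pi_1(B)$ by
$$u^L\beta^{-1}\gamma\,\beta u^{-L}c,$$
where $c$ is a curve with $c_\infty=\hat\lambda$. The vertex corresponding to an inner word $\gamma$ then has label $u^{-k}\gamma\beta u^{-L}c$. As $L\rightarrow\infty$ its geodesic representative converges to
$$\Lambda_\gamma=u^{-k}\gamma\beta\hat\lambda.$$
These limits do not depend on $c$, and the mapping classes which pair the sides $s_j^{\pm1}$ do not depend on $L$. We shall therefore be able to arrange the inner polygon first, then choose $c$, and finally take $L$ large.

\begin{Stmt}{Lemma}\label{neighbours}
As $L\rightarrow\infty$, the label of any fixed good vertex tends projectively to $\lambda^+$. So do the labels of all the vertices adjacent to $1$.
\end{Stmt}

\begin{Pf}
It suffices that $\beta^{-1}\gamma\beta u^{-L}c$ have a projective limit other than $\lambda^-$. For fixed good $\gamma$ this is the definition. Every edge is a fixed good word, except for those of the form $\gamma=t_L\eta$ with $\eta\in\pi_1(Z)$ fixed. For such $\gamma$ the limit is $\beta^{-1}t\lambda^-$, since $\eta\beta\lambda^-\neq\lambda^+$. This differs from $\lambda^-$ because $\beta^{-1}t=t^{-1}p^{-1}t\notin\langle u\rangle$. For the same reason $t^{-1}\beta\lambda^-\neq\lambda^-$, so for $\gamma^{-1}$ the limit is $\beta^{-1}\eta^{-1}\lambda^+$, which again differs from $\lambda^-$.
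\end{Pf}

In particular adjacent vertices have distinct labels for large $L$. In the lateral polygons we represent the labels by geodesics.

To treat the inner polygon, let $\Lambda^+$ be the union of the finitely many laminations containing $\lambda^+$. It is nowhere dense and uniformly transverse to $\hat\lambda$. Choose a thin train track neighbourhood $N$ of $\hat\lambda$, with long branches and trivalent switches \cite{PH}. Thus $N$ is a union of rectangles $[0,1]^2$, foliated by vertical ties and glued along their vertical sides. We arrange that $\Lambda^+$ misses the vertical sides, and meets each rectangle in arcs running from bottom to top, some of which belong to $\lambda^+$. Any lamination close to $\hat\lambda$ lies in $\Int(N)$ and crosses every rectangle from left to right, transversely to the ties. The closure $H$ of $S\backslash N$ consists of discs and ends, and defines a pseudo-metric $d$ as in (\ref{fragment}).

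By the choice of $\hat\lambda$ we can fix $k$ so large that the two extreme laminations $\Lambda_\gamma$ are close to $\hat\lambda$ in this sense. All non-trivial subwords of $u$ are good, so the minimal sublaminations of the various $\Lambda_\gamma$ are distinct, and the $\Lambda_\gamma$ are pairwise transverse. We now move them in two ways.

First apply to each a separate $C^1$-small isotopy, so that \emph{no point lies on three of them}. To see that this is possible, recall from Birman and Series \cite{BS} that a lamination is covered by polynomially many strips of exponentially small width, and so has box dimension one. Take a finite-dimensional family of small diffeomorphisms which moves points submersively. In the product of $S$ with three copies of the parameter space, triple points then form a set of codimension at least three. Its projection to the parameters has measure zero.

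Second, apply to all of them a single isotopy, supported near $H$ and away from the two extreme laminations, which \emph{moves them into $\Int(N)$}. For this one expands a small disc or end which misses them all until it covers a component of $H$.

We keep the name $\Lambda_\gamma$ for the results. The curves of the inner polygon are the images of the geodesic representatives under these same isotopies. For large $L$ they stay pairwise transverse throughout, so they are pairwise in minimal position.

The five sides $s_6^{-1},\ldots,s_{10}^{-1}$ involve six consecutive laminations. A point of $S$ lies on at most two of these, and so avoids both laminations of at least one side. Hence there is a cover $V_1,\ldots,V_5$ as in (\ref{fragment}) such that the closure of $V_j$ misses both laminations of the side $s_{5+j}^{-1}$. The complement of two such laminations is a union of discs and punctured discs, so we may take this closure to be a finite disjoint union of closed discs, annuli around the ends, and cylindrical ends. For large $L$ each component lies in a cell of that side. Let $\epsilon$ be given by (\ref{fragment}).

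\begin{Stmt}{Lemma}\label{match}
Let $z$ avoid both laminations of one of the sides $s_j^{\pm1}$. There is a disc in $\Int(N)$, independent of $c$ and $L$, which for large $L$ lies in the cell matched with the cell containing $z$.
\end{Stmt}

\begin{Pf}
Work in $D$, and let $\psi$ be the action on $\circinf$ of a lift of the mapping class pairing the sides. The point $z$ lies in complementary polygons $P,P'$ of the two laminations. Two such polygons meet exactly when a side of one crosses a side of the other, and this depends only on the cyclic order of the end-points. So the corresponding polygons $\psi P,\psi P'$ for the paired side also meet. Choose a closed disc in their intersection, close to a crossing of two sides.

For large $L$, every lift $\ell$ of either curve has $z$ on the same side as the corresponding lift $\psi\ell$ has the disc. Indeed a sequence of exceptions would subconverge either to a leaf, contradicting the choice of the disc, or to a point of $\circinf$, in which case $z$ and the disc are both eventually on the large side. The cells of two curves in minimal position are determined by these choices of side, as one sees by making the curves geodesic.
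\end{Pf}

For each disc component of each $V_j$, use (\ref{match}) to choose a point which lies on no $\Lambda_\gamma$ and which, for large $L$, lies in the cell of $s_{5+j}$ matched with the cell containing that component. Call these distinct points \emph{roots}. For each root and each of the eight sides $s_1^{\pm1},\ldots,s_4^{\pm1}$, the lemma provides a further disc. Call these the \emph{test discs}. None of this has involved $c$, which we now choose.

\begin{Stmt}{Lemma}\label{spread}
There are a geodesic $c$ with $c_\infty=\hat\lambda$, a graph $\Theta$ as in (\ref{small}), and a compactly supported diffeomorphism $\kappa$ isotopic to the identity, such that
\begin{itemize}
\item every component of $S\backslash\kappa(\Theta)$ has $d$-diameter less than $\epsilon/(3M)$;
\item every test disc has a point of $\kappa(c\cap\lambda^+)$ in its interior;
\item for $L$ large and $\omega$ a geodesic projectively close to $\lambda^+$, the curve $\kappa(\omega)$ is in minimal position with the two extreme curves of the inner polygon.
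\end{itemize}
\end{Stmt}

\begin{Pf}
Let $J$ be a large integer. Since $\hat\lambda$ is a limit of minimal laminations without isolated leaves, there are curves $c$ arbitrarily close to $\hat\lambda$ which cross every rectangle at least $J$ times. By (\ref{limits}) we may assume $c_\infty=\hat\lambda$. We shall make $\kappa$ preserve each rectangle and spread $c$ and $\lambda^+$ into a fine grid.

On the tie at each switch, choose $\kappa$ to fix the corners of the rectangles and to space the points of $c$ evenly between them. In each rectangle choose $J$ arcs from bottom to top, disjoint from $\Lambda^+$, by pushing boundary leaves of $\lambda^+$ slightly into their gaps. Do this so that each of the resulting strips meets $\lambda^+$. Take auxiliary co-ordinates $(\xi,\zeta)\in[0,1]^2$ in which these arcs are level sets of $\xi$, the strands of $c$ are level sets of $\zeta$, and every level set of $\zeta$ is transverse to $\Lambda^+$. Define $\kappa$, from the auxiliary co-ordinates to the original ones, by
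$$(\xi,\zeta)\mapsto\big(A(\xi),\ (1-A(\xi))\,b_0(\zeta)+A(\xi)\,b_1(\zeta)\big).$$
Here $b_0,b_1$ are the maps already chosen on the vertical sides. The diffeomorphism $A$ of $[0,1]$ spaces the $J$ chosen levels evenly, and has very small derivative on the compact set of values taken by $\xi$ on $\Lambda^+$, which misses those levels. Extend $\kappa$ over $H$ and smooth it near the switches, away from $\Lambda^+$.

The strands of $\kappa(c)$ are now close to straight segments, and the arcs of $\kappa(\Lambda^+)$ are as $C^1$-close to ties as we wish. Both families become dense in each rectangle as $J\rightarrow\infty$. Choose an arc of a non-boundary leaf of $\lambda^+$ in every strip and prolong it until it ends on $c$; this defines $\Theta$. Each component of $S\backslash\kappa(\Theta)$ is then either small or contained in a small neighbourhood of one component of $H$. The first two assertions follow for large $J$.

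For the third, $\omega$ meets $N$ in arcs $C^1$-close to those of $\Lambda^+$. The strands of the extreme curves have slopes bounded independently of $L$. So in each rectangle every arc of $\kappa(\omega)$ meets every such strand exactly once, just as for the geodesic representatives.
\end{Pf}

In the outer polygon we keep the two extreme curves already chosen, and represent every other label by the image of its geodesic under $\kappa$. The four other vertices within two steps of an extreme vertex are good, so (\ref{neighbours}) and (\ref{spread}) give condition $(*)$ for large $L$. Glue the outer polygon to the inner one by the identity. Let $f$ be the holonomy around $v$, read in the corner of the outer polygon at $1$. Applying (\ref{small}) after conjugating by $\kappa$, and then (\ref{fragment}), we reach the goal of this section.

\begin{Stmt}{Corollary}\label{pieces}
For large $L$ and for every choice of the remaining gluing maps, $f$ is a product, in any prescribed order, of diffeomorphisms $f_j$ compactly supported in $V_j$.
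\end{Stmt}

\section{Leaves with handles}

To use (\ref{absorb}) we need leaves of positive genus. We obtain them by closing up orbits of the gluing map $\phi$ from the side $x$ to the side $x^{-1}$.

\begin{Stmt}{Lemma}\label{mix}
For large $L$, the image under $\phi$ of the interior of any test disc meets the interior of every test disc.
\end{Stmt}

\begin{Pf}
Conjugate by $\kappa$, so that the curves $c,c_1,c_2,c_3$ at the vertices $1,x,xy,xyx^{-1}$ are geodesic. Then $\phi(c)=c_3$ and $\phi(c_1)=c_2$, and $c_1,c_2,c_3$ tend projectively to $\lambda^+$. Writing $\mu=\beta\lambda^-$ and $i(\cdot,\cdot)$ for geometric intersection number,
$$\frac{i(c,c_1)}{i(c,c_2)}\ \longrightarrow\ \frac{i(\mu,x\mu)}{i(\mu,xy\mu)}\ \in\ (0,\infty).$$
Hence the lengths $|c_1|$ and $|c_2|$ are comparable.

The interior of a test disc contains a fixed arc $I$ of $c$ which crosses $\lambda^+$. The number of points of $I\cap c_1$, and so of $\phi(I)\cap c_2$, is therefore at least a constant multiple of $|c_2|$. If the arcs $\phi(I)\subset c_3$ had bounded length along a subsequence, they would subconverge to a point or a segment of a leaf of $\Lambda^+$. This has zero transverse $\lambda^+$-measure, so the number of intersections would be $o(|c_2|)$. Thus the length of $\phi(I)$ tends to infinity. Any limit of these arcs contains a leaf of $\Lambda^+$ and hence all of $\lambda^+$, which meets the interior of every test disc.
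\end{Pf}

We can now finish the proof of (\ref{criterion}). Fix a large $L$. Draw five arcs from the corner $1$, otherwise disjoint, across the outer and inner polygons. The $j$-th leaves through the side $s_{5+j}^{-1}$, re-enters through $s_{5+j}$, and stops at once at a point $q_j$. In the union of the outer and inner polygons these arcs leave on one side a region $\Omega$ which abuts the sides $x^{\pm1}$ and $s_1^{\pm1},\ldots,s_4^{\pm1}$ and all the points $q_j$. Take a base-point in $\Omega$, inside the inner polygon.

Let $z$ be a root, let $1\leq i\leq4$, and let $\phi_i$ be the gluing map from $s_i$ to $s_i^{-1}$. The cells containing $\phi_i(z)$ and $\phi_i^{-1}(z)$ each contain a test disc. By (\ref{mix}) there is a non-empty open set of points $z'$ in the first cell with $\phi(z')$ in the second. Choose one for every $z$ and $i$, in such a way that all the points $z,z',\phi(z')$ which occur are distinct. By an isotopy within the cells, arrange that
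$$\phi_i(z)=z',\qquad \phi_i\,\phi\,\phi_i=1\ \mbox{ near }z,$$
for every root simultaneously. Consider the path in $B$ which leaves $\Omega$ successively through $s_i$, $x$ and $s_i$ and then returns to the base-point. It lifts to a closed loop, with trivial holonomy, in the leaf through $z$.

For each root these four loops form an embedded rose in the leaf. Its half-edges occur in the cyclic order $s_1,\ldots,s_4,s_1^{-1},\ldots,s_4^{-1}$, so it has a neighbourhood of genus two with one boundary circle. If $z$ was chosen for a component of $V_j$, add a finger to this neighbourhood, running over $\Omega$ and covering $q_j$, and call the result $T_z$. For small discs $U_z$ about the roots, parallel transport gives disjoint embeddings of the products $T_z\times U_z$ in the total space. They avoid the five arcs except at the tips of the fingers.

Choose also a union $U$ of cylindrical neighbourhoods of the ends, missing these products, on which $\phi_1,\ldots,\phi_4$ are the identity. Let $T\subset Z$ be the genus two block which thickens four loops dual to $s_1,\ldots,s_4$, together with arcs in $\Omega$ from the base-point to $Q=\{q_1,\ldots,q_5\}$.

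Next alter the gluing map from $s_{5+j}^{-1}$ to $s_{5+j}$ within its cells, so that it sends each disc component of $V_j$ into the corresponding $\Int(U_z)$, and the components surrounding the ends into $\Int(U)$. The products just constructed do not cross these edges and are undisturbed. By (\ref{pieces}) the holonomy around $v$ is still a product of diffeomorphisms $f_j$ supported in $V_j$. Cut the bundle along the five arcs and reglue over the $j$-th by $f_j^{\pm1}$, with order and signs chosen to make the holonomy around $v$ trivial. Each $f_j$ is trivial in $\Gamma(S)$, so we obtain a flat bundle over $B\backslash Q$ with monodromy $\rho$ and standard holonomy.

The holonomy around $q_j$ is the conjugate of $f_j^{\pm1}$ by the gluing map just chosen. It is therefore supported in $\Int(U)$ and the interiors of the discs $U_z$ belonging to $V_j$. Apply (\ref{absorb}) to the $U_z$-bundle over each $T_z$, punctured at the tip of its finger. This removes the parts supported in the discs and changes nothing near $U$. So $T$, $Q$ and $U$ exhibit $\rho$ as almost flat at $Z$.\quad$\blacksquare$

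\section{Reducible monodromy}

Two tasks remain: to treat the pieces on which the monodromy is elementary, and to reassemble the fibre.

\begin{Stmt}{Lemma}\label{elementary}
Suppose the image of $\rho:\pi_1(B)\rightarrow\Gamma(S)$ is finite, or has a finite index subgroup generated by a pseudo-Anosov class. If $\rho$ is trivial on a genus two block $T$, then it is almost flat at $T$.
\end{Stmt}

\begin{Pf}
The image is realised by a group of homeomorphisms which are smooth off a finite invariant set. In the first case these are isometries of a hyperbolic metric, by Kerckhoff's theorem \cite{Kerckhoff}. In the second they are affine maps of the singular Euclidean structure defined by the two invariant laminations.

Take $q\in\Int(T)$, and free generators for $\pi_1(B\backslash\{q\})$ of which four come from the handles of $T$. Represent these four by the identity. Represent the others by the given homeomorphisms, altered very near the singular points and the ends so as to be smooth and standard. The holonomy around $q$ is then supported in a union $U$ of small discs and ends.
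\end{Pf}

{\sc Proof of (\ref{main}):} Let $C\subset\Sigma_g$ be the canonical reduction system of $G_0$, possibly empty. It is $G$-invariant. Choose one piece $S_i$ from each $G$-orbit of components of $\Sigma_g\backslash C$; there are at most $2g-2$ of these, of finitely many topological types. The stabiliser of $S_i$ defines a finite covering $B_i\rightarrow B$ and a homomorphism $\rho_i:\pi_1(B_i)\rightarrow\Gamma(S_i)$.

If the genus of $B$ is large in terms of $g$, then (\ref{full}) gives disjoint blocks $Y_i\subset B$, each formed by joining as many full blocks as we require. Being pure, $Y_i$ lifts homeomorphically to $B_i$. We claim that $\rho_i$ is almost flat at this lift. If $G_0$ is non-elementary on $S_i$, this follows from (\ref{schottky}) and (\ref{criterion}). Otherwise $\rho_i$ restricted to $Y_i$ factors through $\zz$. It then vanishes on a genus two block as soon as $Y_i$ has genus at least three, and (\ref{elementary}) applies. We obtain data $T_i,Q_i,U_i$, and regard the $T_i$ as disjoint blocks in $B$.

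Let $Q$ be the union of the $Q_i$. Composing with the covering maps, our flat bundles together form a flat bundle over $B\backslash Q$ with fibre $\Sigma_g\backslash C$ and standard holonomy. Truncate the ends far out and glue in an annulus for each curve of $C$, recovering $\Sigma_g$. The group $\pi_1(B\backslash Q)$ is free. The holonomy of each free generator extends over the annuli, and after inserting Dehn twists in their interiors it represents the correct element of $\Gamma_g$. This gives a flat $\Sigma_g$-bundle over $B\backslash Q$ with monodromy $\rho$.

Let $U_i'$ be the union of the truncated $U_i$ with all the inserted annuli. Its components are discs, and annuli whose cores are the distinct curves of $C$. Over $T_i\backslash Q_i$ the holonomy preserves each component and is the identity near its boundary. The holonomy around a point of $Q_i$ is supported in $U_i'$ and is trivial in $\Gamma_g$. Since the twists about the curves of $C$ are independent, it is isotopic to the identity in each component, relative to the boundary. Apply (\ref{absorb}) to every component over every $T_i$. The resulting flat connection has trivial holonomy around each point of $Q$, so its holonomy descends to a lift $\pi_1(B)\rightarrow\Diff(\Sigma_g)$ of $\rho$.\quad$\blacksquare$

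\begin{Stmt}{Remark}\rm
The last step need not preserve the curves of $C$, and the construction respects no symmetry of the fibre. There is thus no conflict with the obstructions in \cite{BCS}, which concern connections preserving a section or a deck transformation.
\end{Stmt}

The size of the base was used only to find suitable subsurfaces. It cannot simply be removed from the argument: under the point-pushing homomorphism, where base and fibre have the same genus, every simple loop has reducible monodromy. For each $g$, any counterexample to (\ref{question}) must lie over one of the finitely many surfaces of genus less than $h_0(g)$, and we do not know whether one exists.

\end{document}
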